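# Casson and Meng–Taubes formulae in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson derived the formulae of Casson and Meng–Taubes from a rigidity property of field theories built from exterior powers of $H_1(\Sigma)$. We prove rigidity for every theory whose mapping class group representations are algebraic representations of the symplectic group, and apply it to $U(N)$ instanton homology. We obtain a Casson formula for every admissible bundle on every closed 3-manifold. For $b_1\ge2$, the graded Euler characteristic is a product of $N-1$ copies of the Meng–Taubes polynomial. The case $N=3$ proves a conjecture of Daemi, Iida and Scaduto.

## 1. Introduction

### Notation

Put $y=t+t^{-1}$ and $z^2=y-2$. Let $\mathcal L=\mathbb C[y]$ be the space of symmetric Laurent polynomials, and $\mathcal L_g$ the subspace of degree at most $g$. A *form of degree $k$* is a function on $\mathcal L$ whose restriction to each $\mathcal L_g$ is a homogeneous polynomial of degree $k$.

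Let $Y$ be a closed connected oriented 3-manifold. A connected non-separating oriented surface $\Sigma\subset Y$ determines an infinite cyclic cover, with Alexander polynomial $\Delta_{Y,\Sigma}\in\mathcal L$.

If $b_1(Y)\ge2$, let $\Delta_Y=\sum_h n_hh\in\mathbb Z[H_1(Y)/\mathrm{Tors}]$ be the symmetrized multivariable Alexander polynomial, and put
$$SW_Y(\Gamma)=\sum_h n_he^{h\cdot\Gamma},\qquad \Gamma\in H_2(Y;\mathbb C).$$
By Meng–Taubes [MT], this is the generating function of the Seiberg–Witten invariants. As in [Do], we work up to an overall sign.

Fix $N\ge2$. A 1-cycle $\gamma\subset Y$ is *admissible* if its intersection number with some surface is coprime to $N$. The $U(N)$ instanton homology $I^N(Y,\gamma)$ over $\mathbb C$ is then defined [KM1]. It carries commuting operators $\mu_r(x)$ and $\mu_r(\Gamma)$ for $2\le r\le N$, where $x$ is a point and $\Gamma\in H_2(Y;\mathbb C)$. For $\omega\in\mathbb C^{N-1}$, write $I^N(Y,\gamma)_\omega$ for the joint generalized eigenspace of the $\mu_r(x)$.

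### Previous results

* **Rank two.** Donaldson [Do] treated rank two and the Seiberg–Witten theory for a homology $S^1\times S^2$. See Nguyen [Ng] for analytic foundations and Kerler [Ke] for the structure of these theories. Graded Euler characteristics in rank two were computed for knots by Kronheimer–Mrowka [KM3] and Lim [Li], and for sutured manifolds by Li–Ye [LY].
* **Higher rank, ungraded.** Frohman [Fr], Frohman–Nicas [FN] and Boden–Nicas [BN] studied $SU(N)$ Casson invariants defined by finite-dimensional intersection theory. They expressed them through the Alexander polynomial for fibred knots and for null-homologous knots in rational homology spheres. Kronheimer [Kr] computed a degree-zero $U(N)$ invariant of knot-surgered $K3$ surfaces. Daemi–Iida–Scaduto [DIS] proved that framed $U(N)$ instanton homology has Euler characteristic $|H_1|^{N-1}$.
* **Higher rank, graded.** Daemi–Xie [DX] defined the $U(3)$ knot homology $KHI^3$. A formula for its bigraded Euler characteristic is conjectured in [DIS, §9]. It is derived there conditionally, using the physical predictions of Mariño–Moore [MM].

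I know of no earlier unconditional general formula for the graded Euler characteristic in any rank $N\ge3$.

### New results

The first theorem replaces Section 5 of [Do]. Its terms are defined in §2. It makes no assumption on which algebraic representations occur, on their multiplicities, or on the homology of the cobordisms.

**Theorem A.** *Every algebraic TQFT splits as $V=\bigoplus_{k\ge0}V^{(k)}$. For each natural endomorphism $u$ there is a form $P_u^{(k)}$ of degree $k$, linear in $u$, such that*
$$\operatorname{Str}\big(uV(W)\mid V_g^{(k)}\big)=\pm P^{(k)}_u(\Delta_W)$$
*for every $g$ and every cobordism $W\colon S_g\to S_g$. The sign is independent of $u$.*

**Theorem B (Casson formula).** *Let $\Sigma\subset Y$ be connected, with $\gamma\cdot\Sigma\equiv d \pmod N$ and $d$ coprime to $N$. Then*
$$\chi\big(I^N(Y,\gamma)\big)=\pm N\lambda_{N,d}(\Delta_{Y,\Sigma}),$$
*where $\lambda_{N,d}$ is the explicit form of degree $N-1$ defined in §4.*

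*Moreover, for each $\xi\in\mathbb C^{2N-2}$ there is a form $P_\xi$ of degree $N-1$, depending only on $N,d,\xi$, such that the generalized $\xi$-eigenspace of $(\mu_r(\Sigma),\mu_r(x))_r$ has Euler characteristic $\pm P_\xi(\Delta_{Y,\Sigma})$. The sign is independent of $\xi$.*

If $\Delta=\sum C_{2k}z^{2k}$, then $\lambda_{2,1}=C_2$, which is Casson's formula, and $\lambda_{3,d}=C_2^2+2C_0C_4$. The form $\lambda_{N,d}$ itself is not new. For $b_1=1$, the first assertion is the Floer-theoretic counterpart of [FN, BN].

**Theorem C (Meng–Taubes formula).** *The operators $\mu_r(x)$ have exactly $N$ joint eigenvalues $\omega$ on $I^N(T^3,S^1\times\mathrm{pt})$. For each of them there are constants $\ell_{jr}$, depending only on $N$ and $\omega$, with the following property. For every admissible $(Y,\gamma)$ with $b_1(Y)\ge2$,*
$$\operatorname{Str}\Big(e^{\sum_r\mu_r(\Gamma_r)}\;\Big|\;I^N(Y,\gamma)_\omega\Big)=\pm\prod_{j=1}^{N-1}SW_Y\Big(\sum_{r=2}^N\ell_{jr}\Gamma_r\Big)\tag{1}$$
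*as functions of $\Gamma_2,\dots,\Gamma_N\in H_2(Y;\mathbb C)$. For all other $\omega$ the supertrace vanishes. Also $\chi(I^N(Y,\gamma))=\pm N\,SW_Y(0)^{N-1}$.*

*For $N=3$ and $\omega=(3,0)$, the right side of (1) is*
$$\pm\, SW_Y\big(\sqrt3\,\Gamma_2+\sqrt{-3}\,\Gamma_3\big)\;SW_Y\big(\sqrt3\,\Gamma_2-\sqrt{-3}\,\Gamma_3\big).$$

**Corollary D (the conjecture of [DIS, §9]).** *For every knot $K$ in an integer homology sphere,*
$$\sum_{a,b}\chi\big(KHI^3(K;a,b)\big)\,t_2^at_3^b=\pm\Delta_K(t_2t_3)\,\Delta_K(t_2t_3^{-1}).$$
*In particular, if $\Delta_K=\sum a_it^i$, then $\dim KHI^3(K)\ge(\sum|a_i|)^2$.*

For $N\ge4$, equation (12) characterizes the $\ell_{jr}$ in terms of the Floer homology of $S^1\times\Sigma_2$. I do not evaluate them or prove that they are nonzero.

## 2. Rigidity

### Definitions

Let $S_g$ be the oriented surface of genus $g$ with one boundary circle. Let $H_g=H_1(S_g;\mathbb C)$, with symplectic basis $a_j,b_j$. Cobordisms $S_g\to S_h$ are connected, oriented, and products along the boundary circle.

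Given $W\colon S_g\to S_g$, cap it off with $D^2\times[0,1]$ and glue the ends. This gives a pair $(Y,\Sigma)$, and we put $\Delta_W=\Delta_{Y,\Sigma}$.

An **algebraic TQFT** consists of finite-dimensional $\mathbb Z/2$-graded complex vector spaces $V_g$ and homogeneous maps $V(W)$, defined and functorial up to sign. We require that each mapping class $\varphi$ act as $\pm\rho(\varphi_*)$, where $\rho$ is a rational, grading-preserving representation of $Sp(H_g)$ on $V_g$.

A **natural endomorphism** is a family of even maps $u\colon V_g\to V_g$ commuting with every $V(W)$.

Let $i\colon S_g\to S_{g+1}$ be the 1-handle with belt circle $a_{g+1}$. Let $p\colon S_{g+1}\to S_g$ be the cancelling 2-handle along $b_{g+1}$. By Morse theory, every $W\colon S_g\to S_g$ has the form $p^r\varphi\, i^r$.

We use the same letters for the induced maps, with signs chosen so that $pi=1$. We shift the gradings of the $V_g$ so that $i$ and $p$ are even. This changes supertraces only by signs.

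We repeatedly remove signs by the following *density argument*. Suppose two regular maps from an irreducible variety to a vector space agree up to sign at each point of a Zariski dense set. Then they agree up to one global sign, which can be read off at any point where they are nonzero.

### Proof of Theorem A

**Step 1: symmetries of the handle maps.** Write $H_{g+r}=H_g\oplus A\oplus A'$, where $A$ is spanned by the new $a_j$ and $A'$ by the new $b_j$. The stabilizers of $A$ and $A'$ have common Levi factor $Sp(H_g)\times GL(A)$. Call their unipotent radicals $U$ and $U'$.

For $(B,C)\in Sp(H_g)\times SL(A)$, $n\in U$ and $n'\in U'$, we claim that
$$\rho\big((B,C)n\big)\,i^r=i^r\rho(B),\qquad p^r\rho\big(n'(B,C)\big)=\rho(B)\,p^r.\tag{2}$$

The integral points of $(Sp(H_g)\times SL(A))\ltimes U$ are induced by diffeomorphisms of the compression body $i^r$. One uses mapping classes of $S_g$, slides of the 1-handles, and twists along compressing discs. So the first identity holds up to sign at integral points. These are Zariski dense in this connected group, and the sign at the identity is $+$. The second identity is the same argument upside down.

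**Step 2: the splitting.** For $M\in SL_2(\mathbb C)$ acting on the last handle, put $h(M)=p\,\rho(1\oplus M)\,i$.

For integral $M$, this is induced by the connected sum of the product cobordism with a closed manifold of Heegaard genus at most one. A connected summand can be moved through any connected cobordism, so $h(M)V(W)=\pm V(W)h(M)$. By density, $h(M)$ is a natural endomorphism for every $M$.

Let $\tau_j(q)$ multiply $a_j$ by $q$ and $b_j$ by $q^{-1}$, and put $h(q)=p\,\rho(\tau_{g+1}(q))\,i$ on $V_g$. By (2),
$$\rho(\tau_{g+2}(q))\,i^2=\rho(\tau_{g+1}(q))\,i^2=i\,\rho(\tau_{g+1}(q))\,i .$$
Apply $p$ and use the naturality of $h(q)$. This gives
$$\rho(\tau_{g+1}(q))\,i=h(q)\,i=i\,h(q).\tag{3}$$

Hence $h$ is a rational representation of $\mathbb C^*$. Let $V_g^{(k)}$ be its weight-$k$ space. These spaces are preserved by all cobordism maps and all natural endomorphisms. By (2) and (3), the nonzero vectors of $i(V_g^{(k)})$ are highest weight vectors of weight $k$ for the last $SL_2$. So $k\ge0$.

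The group $GL(A)$ is generated by $SL(A)$ and $\tau_{g+r}$. Therefore (2) and (3) give
$$p^r\rho\big(n'(B,C)n\big)\,i^r=(\det C)^k\rho(B)\quad\text{on }V_g^{(k)},\qquad C\in GL(A).\tag{4}$$

**Step 3: the Alexander polynomial.** For $B\in Sp(H_g)$, put
$$\Delta_B=(-t)^{-g}\det(1-tB)\in\mathcal L_g.$$
For $M\in Sp(H_{g+r})$, write the induced map $H_g\oplus A\to H_{g+r}/A'=H_g\oplus A$ in blocks $M_{ij}$, and put
$$\delta_M=(-t)^{-g}\det\begin{pmatrix}1-tM_{11}&M_{12}\\-tM_{21}&M_{22}\end{pmatrix}.$$

On the dense open set $\det M_{22}\ne0$ we have $M=n'(B,C)n$, where $C=M_{22}$ and $B=M_{11}-M_{12}M_{22}^{-1}M_{21}$. Taking the Schur complement gives
$$\delta_M=\det C\cdot\Delta_B.\tag{5}$$
In particular $\delta_M\in\mathcal L_g$ for every $M$.

Now let $W=p^r\varphi\,i^r$ and $M=\varphi_*$. Integrally, $H_1(W)=H_{g+r}/(MA+A')$. By Mayer–Vietoris, the Alexander module is the quotient of $H_1(W)[t^{\pm1}]$ by the elements $v-tMv$ with $v\in H_g$. The displayed matrix presents this module, so $\delta_M=\pm\Delta_W$.

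**Step 4: the forms.** Fix $u$ and $k$. The function $B\mapsto\operatorname{Str}(u\rho(B)\mid V^{(k)}_g)$ is a regular class function on $Sp(H_g)$. It is therefore a polynomial in the coefficients of $\Delta_B$.

Every element of $\mathcal L_g\setminus\mathcal L_{g-1}$ equals $c\Delta_B$ for some $B$ and a unique $c\neq0$. Define
$$P_g(c\Delta_B)=c^k\operatorname{Str}\big(u\rho(B)\mid V^{(k)}_g\big).$$
This is a homogeneous rational function of degree $k$ on $\mathcal L_g$, regular off the hyperplane $\mathcal L_{g-1}$. For $g=0$ it is a polynomial, since $k\ge0$. By (4) and (5),
$$\operatorname{Str}\big(u\,p^r\rho(M)\,i^r\mid V^{(k)}_g\big)=P_g(\delta_M)\qquad\text{when }\det M_{22}\neq0.\tag{6}$$

*$P_g$ is a polynomial.* Let $g\ge1$ and $r=1$. Let $M$ act by $B'$ on $H_{g-1}$, by
$$E(c,q)=\begin{pmatrix}0&-c\\1&q\end{pmatrix},\qquad c\ne0,$$
on $\langle a_g,a_{g+1}\rangle$, and by the inverse transpose on $\langle b_g,b_{g+1}\rangle$. Then $M_{22}=q$, and (5) gives
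$$\delta_M=\Delta_{B'}\cdot(c+q^2/c-qy).$$
As $q\to0$, this tends to $c\Delta_{B'}$, a general point of $\mathcal L_{g-1}$. The left side of (6) stays bounded. So $P_g$ has no pole along $\mathcal L_{g-1}$ and is a polynomial. By continuity, (6) holds for all $M$.

*$P_g$ restricts to $P_{g-1}$.* Let $\sigma$ be the matrix $M$ above with $B'=1$, $c=1$ and $q=0$. It is induced by a mapping class exchanging the last two handles. The corresponding cobordism consists of a 1-handle and a disjoint 2-handle. Attaching them in the other order gives $p\rho(\sigma)i=\pm ip$ on $V_g$.

By (2), $\rho(\sigma)i^2=i^2$. Composing on the right with $i$ therefore shows that the sign is $+$. Now (6) gives
$$P_g(\Delta_{B'})=\operatorname{Str}\big(u\rho(B'\oplus1)\,ip\mid V_g^{(k)}\big)=\operatorname{Str}\big(u\rho(B')\mid V^{(k)}_{g-1}\big)=P_{g-1}(\Delta_{B'}).$$

By homogeneity and density, the $P_g$ fit together into a form $P^{(k)}_u$. Equation (6) and Step 3 prove the theorem. ∎

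The next proposition identifies the degrees that occur.

**Proposition 1.** *Suppose that only finitely many $V^{(k)}$ are nonzero, and that $\rho(-1)$ is the parity operator up to sign on each $V_g$. Suppose that $Q$ is a form of degree $m$ with $\operatorname{Str}\rho(B)=\pm Q(\Delta_B)$ for all $g\ge2$ and $B\in Sp(2g,\mathbb Z)$. Then $V=V^{(m)}$ and $P^{(m)}_1=\pm Q$.*

*Proof.* Let $P=\sum_kP_1^{(k)}$ and $R=P^2-Q^2$. The restrictions $R_g=R|_{\mathcal L_g}$ have bounded degree.

For $g\ge2$, density shows that $R_g$ vanishes on the affine hyperplane $\{\Delta_B\}$. This hyperplane is parallel to $\mathcal L_{g-1}$ and disjoint from it. So $R_g$ has a linear factor that restricts to a nonzero constant on $\mathcal L_{g-1}$. If $R_{g-1}\ne0$, it follows that $\deg R_g>\deg R_{g-1}$. Bounded degree therefore forces $R=0$, and hence $P=\pm Q$.

Comparing homogeneous parts gives $P_1^{(k)}=0$ for $k\ne m$. Finally, taking $B=-1$, we have $\dim V_g^{(k)}=|P_1^{(k)}(\Delta_{-1})|$. ∎

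## 3. Facts from gauge theory

We use the following known results, in the conventions of [DIS, §2].

**(F1) Functoriality and gluing** ([KM1], [DX, §§2, 3, 6]). The space $I^N(Y,\gamma)$ is finite-dimensional and $\mathbb Z/2$-graded. Together with its operators, it depends up to isomorphism only on the class of $\gamma$ modulo $N$. The operator $\mu_r(\Gamma)$ is linear in $\Gamma$.

A 4-dimensional cobordism with a 2-cycle and admissible ends induces a homogeneous map, defined up to sign. This map intertwines the operators of homologous classes. Disjoint unions give tensor products. Gluing gives composition, up to a nonzero constant when the gluing locus is disconnected.

Gluing the two ends of a self-cobordism gives the supertrace. More precisely, the supertrace with any polynomial in the $\mu$-classes inserted equals the corresponding Donaldson invariant of the closed manifold with a long neck, up to an overall sign and a nonzero factor depending only on $N$.

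**(F2) A circle times a surface** ([DX, §3], [DIS, §2]; due to Muñoz [Mu] for $N=2$). Let $0<d<N$ be coprime to $N$, and put
$$V_g=I^N\big(S^1\times\Sigma_g,\;S^1\times\{d\text{ points}\}\big).$$
This is a $\mathbb Z/4N$-graded ring, whose unit is the relative invariant of $D^2\times\Sigma_g$. It is generated by

* the even classes $\alpha_r=\mu_r(\Sigma_g)$ and $\beta_r=\mu_r(x)$, of degrees $2r-2$ and $2r$;
* the odd classes $\psi_r(\eta)=\mu_r(\eta)$, linear in $\eta\in H_g$;
* a class $\varepsilon$ of degree $-4d$ with $\varepsilon^N=1$, obtained by adding $\Sigma_g$ to the 2-cycle of the product cobordism.

Filter $V_g$ by degree in $\alpha,\beta,\psi$. The associated graded ring is $H^*(\mathcal N_g)[\varepsilon]/(\varepsilon^N-1)$ with its Atiyah–Bott generators. Here $\mathcal N_g$ is the moduli space of stable bundles of rank $N$ with fixed determinant of degree $d$. The gluing pairing on $V_g$ is nondegenerate, and the $\beta_r$ are self-adjoint.

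**(F3) Rank three** ([DIS, §2], building on [DX]). For $N=3$ and $g\ge1$, the joint eigenvalues of $(\alpha_2,\alpha_3)$ that occur with $(\beta_2,\beta_3)=(3,0)$ are
$$(\sqrt3\,a,\sqrt{-3}\,b),\qquad a,b\in\mathbb Z,\quad |a|+|b|\le 2g-2,\quad a\equiv b \pmod 2.$$
The generalized eigenspace for $(a,b)=(2g-2,0)$ is one-dimensional.

## 4. The Casson formula

### The form $\lambda_{N,d}$

Put
$$R_n=\frac{\prod_{j=1}^n\Delta(t^{2j-1})}{(1-t^{2n})\prod_{j=1}^{n-1}(1-t^{2j})^2},$$
$$\Lambda(\Delta;t)=\frac{1-t^2}{\Delta(t)}\sum_{n_1+\dots+n_k=N}\frac{(-1)^{k-1}\,t^{2e(n)}\,R_{n_1}\cdots R_{n_k}}{\prod_{i<k}\big(1-t^{2(n_i+n_{i+1})}\big)}.$$
The sum is over ordered partitions into positive parts. With braces denoting fractional part,
$$e(n)=\sum_{i<k}(n_i+n_{i+1})\Big\{\frac{(n_1+\dots+n_i)d}{N}\Big\}-\sum_{i<j}n_in_j .$$
Each $R_n$ contains the factor $\Delta(t)$. So $\Lambda$ is a form of degree $N-1$ in $\Delta$, with coefficients in $\mathbb Q(t)$.

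We use Frohman's equivariant version of the Atiyah–Bott recursion, together with Zagier's solution of that recursion ([Fr], [Za]; see [BN]). For $g\ge2$ and $B\in Sp(2g,\mathbb Z)$, they give
$$\sum_j(-t)^j\operatorname{Tr}\big(B\mid H^j(\mathcal N_g)\big)=(-1)^{g(N-1)}t^{g(N^2-1)}\Lambda(\Delta_B;t).\tag{7}$$
The left side is a polynomial in $t$. By density and homogeneity, $\Lambda(\Delta;t)$ is regular at $t=1$ for every $\Delta$. Define
$$\lambda_{N,d}(\Delta)=\Lambda(\Delta;1).$$

For example, when $N=3$,
$$t^8\Lambda=\frac{\Delta(t^3)\Delta(t^5)-y^2\Delta(t)\Delta(t^3)+(y^2-1)\Delta(t)^2}{y^2(y^2-1)(y^2-4)^2},$$
whose value at $t=1$ is $C_2^2+2C_0C_4$.

### Proof of Theorem B

We may take $0<d<N$. Given $W\colon S_g\to S_h$, let $\widehat W=W\cup(D^2\times[0,1])$. Let $V(W)$ be the map induced by $S^1\times\widehat W$, with the 2-cycle $S^1\times\{d\text{ points}\}\times[0,1]$. By (F1), this is functorial up to sign, and $\alpha_r,\beta_r$ are natural endomorphisms. So are the projections $e_\xi$ onto their joint generalized eigenspaces.

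*The theory is algebraic.* A mapping class $\varphi$ acts by a diffeomorphism that extends over $D^2\times\Sigma_g$. So it fixes the unit up to sign. It commutes with $\alpha_r,\beta_r,\varepsilon$ and carries $\psi_r(\eta)$ to $\psi_r(\varphi_*\eta)$. By (F2), its action is induced, up to sign, from the action of $\varphi_*$ on
$$\mathbb C[\alpha,\beta,\varepsilon]\otimes\Lambda^*(H_g\otimes\mathbb C^{N-1}).$$
The ideal of relations is invariant under $Sp(2g,\mathbb Z)$, hence under its Zariski closure $Sp(H_g)$. Thus $V$ is an algebraic TQFT.

*Only the degree $N-1$ occurs.* The same description shows that the weights of each $\tau_j$ are at most $N-1$. So $V^{(k)}=0$ for $k>N-1$, by (3). It also shows that $\rho(-1)$ is the parity operator up to sign. Passing to the associated graded ring and using (7), we get
$$\operatorname{Str}\rho(B)=\pm N\lambda_{N,d}(\Delta_B).$$
By Proposition 1, $V=V^{(N-1)}$ and $P_1^{(N-1)}=\pm N\lambda_{N,d}$. Put $P_\xi=P^{(N-1)}_{e_\xi}$.

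*Cutting $S^1\times Y$ in two ways.* Let $(Y,\gamma,\Sigma)$ be as in the theorem. Since $d$ is invertible modulo $N$, we have $\gamma\equiv d\gamma_0 \pmod N$ for a class with $\gamma_0\cdot\Sigma=1$. Represent $\gamma_0$ by a circle meeting $\Sigma$ once, and replace $\gamma$ by $d\gamma_0$. Cutting along $\Sigma$ and removing a neighbourhood of $\gamma_0$ gives $W\colon S_g\to S_g$ with $\Delta_W=\Delta_{Y,\Sigma}$.

Cut $(S^1\times Y,\,S^1\times\gamma)$ either along $Y$ or along $S^1\times\Sigma$. By (F1), for every polynomial $f$,
$$\operatorname{Str}\big(f(\mu(\Sigma),\mu(x))\mid I^N(Y,\gamma)\big)=\pm\operatorname{Str}\big(f(\alpha,\beta)\,V(W)\big).\tag{8}$$

Here $b^+(S^1\times Y)=b_1(Y)$. So when $b_1(Y)=1$, we must check that the two long-neck metrics lie in the same chamber. Give $S^1$ length $L$, and give $Y$ a neck $[0,R]\times\Sigma$. Let $\eta$ be the harmonic 1-form on $Y$ dual to $\Sigma$. It minimizes the norm in its class, so $\|\eta\|^2\le\operatorname{Area}(\Sigma)/R$. Up to sign and scale, the self-dual harmonic form has period $L$ on $T_0=S^1\times\gamma_0$ and period $\|\eta\|^2$ on $\Sigma$.

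A reducible instanton $E=E_1\oplus E_2$ gives an anti-self-dual integral class
$$c=Nc_1(E_1)-\operatorname{rk}(E_1)\,c_1(E).$$
Coprimality gives $c(\Sigma)\ne0$. The energy is bounded in terms of $\deg f$, and this bounds $|c^2|=2|c(\Sigma)c(T_0)|$. Anti-self-duality gives $|c(\Sigma)|L=|c(T_0)|\,\|\eta\|^2$, which then bounds $LR$. So there are no reducibles in the connected region where $LR$ is large. This region contains both limits, and (8) holds.

Finally, choose $f$ to give the projection for $\xi$ on both $I^N(Y,\gamma)$ and $V_g$, or take $f=1$. Theorem A completes the proof. ∎

## 5. Tori

From now on $d=1$ and $m=N-1$. The three lemmas in this section are essentially known. Compare [DX, §5] for $N=3$, and [Xi] for the approach through the four-torus. We give proofs for all $N$.

Since $\mathcal N_1$ is a point, (F2) gives $V_1=\mathbb C[\varepsilon]/(\varepsilon^N-1)$.

**Lemma 2.** *On $V_1$, the operator $\beta_2$ has $N$ distinct eigenvalues, and every $\alpha_r$ is zero.*

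*Proof.* By degree, $\beta_2=c\,\varepsilon^{-1}$ for a constant $c$. We must show that $c\ne0$. By (F1), $\operatorname{Str}(\varepsilon\beta_2)=\pm Nc$ is a nonzero multiple of $\int_{\mathcal M}\mu_2(x)$. Here $\mathcal M$ is the four-dimensional moduli space of instantons of energy $1/N$ on $T^4$, with $c_1$ the sum of two complementary coordinate tori.

Regard $T^4$ as a product $X$ of elliptic curves, with $c_1=\theta$ the product principal polarization and $c_2=1$. Choose a flat Kähler metric in an integral class $H$ with $H\cdot\theta$ coprime to $N$. Then there are no reducibles. The Weitzenböck formula shows that $\mathcal M$ is regular, and $\mathcal M$ is compact because the energy is less than $1$. So $\mathcal M$ is the smooth compact complex surface of stable bundles with these Chern classes and fixed determinant. Its orientation is the complex one, up to a global sign.

The space $\mathcal M$ is nonempty. Indeed, on an abelian surface, stable sheaves exist for a general polarization and any primitive algebraic Mukai vector $v$ of positive rank with $v^2\ge2$ [Yo]. Take $v=(N,\theta,0)$. By coprimality, $H$ lies on no wall and these sheaves are slope stable. They are locally free, by the Bogomolov inequality for their double duals.

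Fix $E\in\mathcal M$. Let $\widetilde X$ be the identity component of
$$\{(a,L)\in X\times\operatorname{Pic}^0X:\ \det(t_a^*E\otimes L)\cong\det E\},$$
where $t_a$ is translation. This is a finite cover of $X$. The map $(a,L)\mapsto t_a^*E\otimes L$ sends it holomorphically to the component of $\mathcal M$ containing $E$.

The universal projective bundle over $\mathcal M\times\{x\}$ pulls back to the pullback of $\mathbb P(E)$ under $(a,L)\mapsto x+a$. Its rational second Chern number is $\deg(\widetilde X\to X)/N>0$. A holomorphic map has nonnegative degree, so $\mu_2(x)$ has positive integral over the component of $E$. This holds for every component, so $c\ne0$.

For the second claim, write $T^3=S^1\times T$ and let $T'$ be another coordinate torus. The primitive class $T_n=(1+nN)T+T'$ satisfies $\gamma\cdot T_n\equiv1\pmod N$. After changing $\gamma$ modulo $N$, the triple $(T^3,\gamma,T_n)$ is diffeomorphic to the standard one. So the spectrum of $\mu_r(T_n)$ does not depend on $n$.

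If $(a,a')$ is a joint eigenvalue of $(\mu_r(T),\mu_r(T'))$, then $(1+nN)a+a'$ takes only finitely many values. Hence $a=0$. Thus $\alpha_r$ is nilpotent, and it vanishes because the ring $V_1$ is reduced. ∎

Let $\Omega$ be the set of the $N$ joint eigenvalues of the $\beta_r$ on $V_1$. Each eigenspace is a line.

**Lemma 3.** *Suppose a torus $T\subset Y$ meets $\gamma$ once. Then the $\mu_r(T)$ vanish on $I^N(Y,\gamma)$, and the joint eigenvalues of the $\mu_r(x)$ lie in $\Omega$.*

*Proof.* Remove a neighbourhood of $\{\frac12\}\times T$ from $[0,1]\times Y$. This gives a map $V_1\otimes I^N(Y,\gamma)\to I^N(Y,\gamma)$. Up to a fixed nonzero factor, it sends $f(\alpha,\beta)\otimes v$ to $f(\mu(T),\mu(x))v$. So every relation among the $\alpha_r,\beta_r$ in $V_1$ holds on $I^N(Y,\gamma)$. ∎

**Lemma 4 (Floer's excision).** *For $j=1,2$, let $T_j\subset Y_j$ be a torus meeting $\gamma_j$ once. Form $(Y,\gamma)$ by cutting along the tori and regluing crosswise. For $\omega\in\Omega$, the saddle cobordism induces an isomorphism*
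$$I^N(Y_1,\gamma_1)_\omega\otimes I^N(Y_2,\gamma_2)_\omega\to I^N(Y,\gamma)_\omega.$$

*Proof.* We follow Floer's argument, as presented in [KM2]. Each composite of the saddle cobordism with its reverse is connected and contains a neck $S^1\times T$. Cutting this neck and capping with two copies of $D^2\times T$ gives a product cobordism.

On the $\omega$-eigenspaces we may insert the projection $\pi_\omega$ on both sides of the neck, since it is a polynomial in the point classes. The two caps give the map $v\mapsto\langle v,1\rangle1$ on $V_1$. The image of $\pi_\omega$ is the line spanned by $\pi_\omega1$. So the capping map, with $\pi_\omega$ on both sides, equals $\langle\pi_\omega1,\pi_\omega1\rangle\,\pi_\omega$.

This scalar is nonzero, because the pairing is nondegenerate and distinct eigenspaces are orthogonal. Hence both composites are nonzero multiples of the identity. ∎

## 6. The product formula

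Fix $\omega\in\Omega$. For $s=(s_2,\dots,s_N)$ and $D\in\mathcal L$, put
$$F_s(D)=\pm\sum_{\nu\in\mathbb C^m}e^{\nu\cdot s}P_{(\nu,\omega)}(z^2D).$$
On each $\mathcal L_g$ the sum is finite, and $F_s$ is a form of degree $m$. The identity matrix in genus one has $\Delta_B=-z^2$. So by Lemma 2 we can choose the sign to make $F_s(1)=1$ for all $s$.

For $b_1(Y)\ge2$ and a primitive class $\Sigma$, the standard relation between Alexander polynomials and Milnor torsion [Tu] gives
$$\Delta_{Y,\Sigma}=\pm z^2D_{Y,\Sigma},\qquad D_{Y,\Sigma}(t)=\sum_hn_ht^{h\cdot\Sigma}.$$
Every primitive class is represented by a connected surface. So if $\gamma\cdot\Sigma\equiv1\pmod N$, Theorem B says that
$$\operatorname{Str}\big(e^{\sum s_r\mu_r(\Sigma)}\mid I^N(Y,\gamma)_\omega\big)=\pm F_s(D_{Y,\Sigma}),\tag{9}$$
with a sign independent of $s$. We determine $F_s$ from two functional equations.

### The knot closures

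Let $K$ be a knot in an integer homology sphere. Form $Z_K$ by gluing $S^1\times S_1$ to the exterior of $K$, matching $S^1$ with the meridian and $\partial S_1$ with the longitude.

Let $c,c'\subset S_1$ be curves meeting once. Put $T=S^1\times c$ and $\gamma=c'$, and let $\bar S$ be a Seifert surface capped off by $S_1$. Then $\gamma\cdot T=1$ and $\gamma\cdot\bar S=0$.

Let $\mathfrak m$ be the class of the meridian. The two pieces of $Z_K$ have Milnor torsions $\Delta_K(\mathfrak m)/(\mathfrak m-1)$ and $\mathfrak m-1$. By multiplicativity of torsion,
$$\Delta_{Z_K}=\pm\Delta_K(\mathfrak m).\tag{10}$$

**Lemma 5.** *For all $D,D_1,D_2\in\mathcal L$ and all integers $n\ge0$,*
$$F_s\big(D(t^n)\big)=F_{ns}(D),\qquad F_s(D_1D_2)=F_s(D_1)F_s(D_2).$$

*Proof.* Put
$$\chi_K(s)=\operatorname{Str}\big(e^{\sum s_r\mu_r(\bar S)}\mid I^N(Z_K,\gamma)_\omega\big).$$
The class $n\bar S+T$ is primitive. It has intersection number $1$ with $\gamma$ and $n$ with $\mathfrak m$. By Lemma 3, $\mu_r(n\bar S+T)=n\mu_r(\bar S)$. So (9) and (10) give
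$$\chi_K(ns)=\pm F_s\big(\Delta_K(t^n)\big).$$
Comparing with the case $n=1$ gives the first identity, up to sign, for $D=\Delta_K$.

Excision along the tori $T$ turns $Z_{K_1}\sqcup Z_{K_2}$ into $Z_{K_1\#K_2}$. In the saddle cobordism, $\bar S_1+\bar S_2$ is homologous to $\bar S$. So Lemma 4 gives $\chi_{K_1\#K_2}=\pm\chi_{K_1}\chi_{K_2}$. This is the second identity, up to sign, for Alexander polynomials of knots.

By Seifert's theorem, every integral $D\in\mathcal L_g$ with $D(1)=1$ is such a polynomial. These are Zariski dense in the hyperplane $D(1)=1$. By density and $F_s(1)=1$, both identities hold on this hyperplane with sign $+$. Homogeneity extends them to all of $\mathcal L_g$. ∎

**Lemma 6.** *There are linear forms $\ell_j(s)=\sum_r\ell_{jr}s_r$, for $1\le j\le m$, such that*
$$F_s(D)=\prod_{j=1}^mD\big(e^{\ell_j(s)}\big).$$

*Proof.* Fix $s$. Since $F_s(1)=1$, the polynomial $c\mapsto F_s(c-y)$ is monic of degree $m$. Write its roots as $w_j(s)+w_j(s)^{-1}$. Factor $D\in\mathbb C[y]$ into linear factors. Multiplicativity and homogeneity then give
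$$F_s(D)=\prod_jD(w_j(s)).$$

The derivative of $F_s$ at $1$ in the direction $D$ is therefore $\sum_jD(w_j(s))$. By the definition of $F_s$, its derivative at $1$ in the direction $y$ is a finite sum $\sum_\nu c_\nu e^{\nu\cdot s}$ with constant coefficients. Differentiating the first identity of Lemma 5 gives
$$\sum_{j=1}^m\big(w_j(s)^n+w_j(s)^{-n}\big)=\sum_\nu c_\nu\,(e^{\nu\cdot s})^n\qquad(n\ge0).\tag{11}$$

The sequences $(w^n)_{n\ge0}$, for distinct $w\in\mathbb C^*$, are linearly independent. Apply this at one value of $s$ for which $\nu\mapsto e^{\nu\cdot s}$ is injective on $\{\pm\nu:c_\nu\ne0\}$. We find that the $c_\nu$ are nonnegative integers, that $c_\nu=c_{-\nu}$, and that $\sum c_\nu=2m$. In particular $c_0$ is even. So the exponents, counted with multiplicity, can be listed as $\pm\ell_1,\dots,\pm\ell_m$.

Now apply linear independence to (11) for arbitrary $s$. The multisets $\{w_j(s)^{\pm1}\}$ and $\{e^{\pm\ell_j(s)}\}$ agree. Since $D$ is symmetric, the lemma follows. ∎

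### Proof of Theorem C for general $N$

Both sides of (1) are finite exponential sums in $(\Gamma_2,\dots,\Gamma_N)$, with exponents in $H^2(Y;\mathbb C)^m$.

The primitive classes $\Sigma$ with $\gamma\cdot\Sigma\equiv1\pmod N$ are Zariski dense in $H_2(Y;\mathbb C)$. To see this, choose an integral basis in which $\gamma$ pairs to zero with all vectors but the first. The congruence then fixes the first coordinate $x_1$ modulo $N$. Since $b_1\ge2$, we can ensure primitivity by taking any $x_2\equiv1\pmod{x_1}$, with the other coordinates arbitrary.

Choose such a $\Sigma$ so that evaluation on $\Sigma$ is injective on the finite set of exponents occurring on either side. By (9) and Lemma 6, the two sides agree up to one sign when $\Gamma_r=s_r\Sigma$. Distinct exponents remain distinct under this substitution. So all coefficients agree, which proves (1).

Now let $\omega\notin\Omega$. By Lemma 3, $I^N(Z_K,\gamma)_\omega=0$. So $P_{(\nu,\omega)}(z^2D)$ vanishes for every $D=\Delta_K$, and hence for every $D$. The same choice of a general $\Sigma$ shows that the supertrace vanishes for every $Y$ with $b_1\ge2$.

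Finally, set $s=0$ and sum over $\omega$. This shows that $P_1^{(m)}(z^2D)$ is a constant multiple of $D(1)^m$. The constant is $\pm N$, as we see from $V_1$. Hence $\chi(I^N(Y,\gamma))=\pm N\,SW_Y(0)^{N-1}$. ∎

### The constants, and the case $N=3$

For $B\in SL_2(\mathbb C)$ we have $\Delta_{B\oplus1}=-z^2(\operatorname{tr}B-y)$. So Lemma 6 gives, for every $N$,
$$\operatorname{Str}\Big(e^{\sum s_r\alpha_r}\rho(B\oplus1)\;\Big|\;(V_2)_\omega\Big)=\pm\prod_{j=1}^{N-1}\big(\operatorname{tr}B-e^{\ell_j(s)}-e^{-\ell_j(s)}\big).\tag{12}$$
This determines the $\ell_j$ up to order and signs.

Take $N=3$ and $\omega=(3,0)$, which lies in $\Omega$ by (F3). Write $(a,b)$ for the linear form $\sqrt3\,as_2+\sqrt{-3}\,bs_3$.

Consider the term of (12) that is linear in $\operatorname{tr}B$. It shows that each $\pm\ell_j$ is a joint eigenvalue of $(\alpha_2,\alpha_3)$ on $(V_2)_\omega$. By (F3), each $\ell_j$ is therefore one of
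$$(0,0),\quad(\pm1,\pm1),\quad(\pm2,0),\quad(0,\pm2).$$

By (F3) again, the generalized eigenspace for $(2,0)$ is a line, on which $Sp(H_2)$ must act trivially. So the coefficient of $e^{(2,0)}$ in (12) is $\pm1$, independently of $B$.

Independence of $B$ implies that no $\pm\ell_j$ equals $(2,0)$. Since the coefficient is nonzero, we have $\ell_1+\ell_2=(2,0)$ after changing the signs of the $\ell_j$. The only possibility in the list is
$$\{\ell_1,\ell_2\}=\{(1,1),(1,-1)\}.$$
This completes the proof of Theorem C. ∎

### Proof of Corollary D

By its definition [DX, §5.3] and Lemma 3, $KHI^3(K)=I^3(Z_K,\gamma)_{(3,0)}$. The summand $KHI^3(K;a,b)$ is the generalized eigenspace of $(\mu_2(\bar S),\mu_3(\bar S))$ for the eigenvalue $(\sqrt3\,a,\sqrt{-3}\,b)$.

Apply Theorem C with $\Gamma_r=s_r\bar S$. By (10), $SW_{Z_K}(s\bar S)=\pm\Delta_K(e^s)$. Setting $t_2=e^{\sqrt3s_2}$ and $t_3=e^{\sqrt{-3}s_3}$ gives the formula.

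The summand in bidegree $(i+j,\,i-j)$ therefore has Euler characteristic $\pm a_ia_j$. These bidegrees are distinct for distinct pairs $(i,j)$, which gives the dimension bound. ∎
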